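\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Biext}{\mathrm{Biext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Rep}{\mathrm{Rep}\,}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DMgm}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\Num}{\mathrm{Num}}
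\newcommand{\Iso}{1\text{-}\mathrm{Isomot}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title[Mixed motives of abelian type and 1-motives]
{Mixed motives of abelian type and tensor products of 1-motives in Voevodsky's category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any perfect field we construct, without vanishing conjectures, a Tannakian category of mixed motives of abelian type with a faithful tensor functor to Voevodsky's category. It contains the 1-motives, and its groups $\Ext^1$ between pure objects are the motivic cohomology groups. We deduce that a morphism between tensor products of Hodge or $\ell$-adic realizations of 1-motives comes from Voevodsky's category if and only if its associated graded is algebraic. We also construct in arbitrary weight the motivic classes predicted by the weak elliptic Zagier conjecture.
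\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Fix a perfect field $k$, and write $\DMgm(k)$ for Voevodsky's category of geometric motives with rational coefficients. By Orgogozo~\cite{O} it contains the bounded derived category of the category $\Iso(k)$ of 1-motives up to isogeny. Bertolin and Mazza~\cite{BM} showed that the morphisms $M_1\otimes M_2\to M_3$ between 1-motives in $\DMgm(k)$ are the biextensions, so that for $k\subset\CC$ they agree with the morphisms of mixed realizations.

This is part of a larger expectation: 1-motives should lie in a Tannakian category of mixed motives inside $\DMgm(k)$, whose extensions are given by motivic cohomology and whose morphisms can be read off from realizations. The usual route to this category is a motivic $t$-structure, which requires the vanishing conjectures of Beilinson--Soul\'e and Beauville. In this paper we construct the Tannakian category, and its functor to $\DMgm(k)$, without any conjecture. Pure motives are always shifted so that their realizations lie in degree $0$.

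\begin{thm}\label{mainthm}
There exist a rigid $\QQ$-linear tensor triangulated category $\cD(k)$, a bounded $t$-structure on it with heart $\MM(k)$, and a conservative tensor triangulated functor $\Phi:\cD(k)\to\DMgm(k)$ with the following properties.
\begin{enumerate}
\item $\MM(k)$ is Tannakian over $\QQ$, and $\Phi$ is faithful on it. Its objects have a weight filtration, and its semisimple objects form the category of numerical motives of abelian type.
\item For semisimple $V,V'\in\MM(k)$ and every $i\ge1$,
\[ \Hom_{\cD(k)}(V,V'[i])\cong\Hom_{\DMgm(k)}(\Phi V,\Phi V'[i]). \]
In particular the right-hand side equals $\Ext^1_{\MM(k)}(V,V')$ for $i=1$, and contains $\Ext^2_{\MM(k)}(V,V')$ for $i=2$.
\item The essential image of $\MM(k)$ consists of all successive extensions, in $\DMgm(k)$, of pure motives of abelian type.
\item $\Iso(k)$ is a Serre subcategory of $\MM(k)$, on which $\Phi$ is Orgogozo's functor. For 1-motives $M_1,\dots,M_l,M$, the functor $\Phi$ is bijective on $\Hom(M_1\otimes\dots\otimes M_l,M)$.
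\end{enumerate}
Up to equivalence, $(\cD(k),\Phi)$ does not depend on the choices made in its construction.
\end{thm}

For example, $\Ext^1_{\MM(k)}(\one,\QQ(n))=K_{2n-1}(k)_\QQ^{(n)}$ for $n\geq1$. If $A$ is an abelian variety, $\Ext^1_{\MM(k)}(\one,h^n(A)(j))$ is the part of $H^{n+1}_{\cM}(A,\QQ(j))$ on which multiplication by $m$ acts as $m^n$. By (4) and~\cite{BM}, $\Hom_{\MM(k)}(M_1\otimes M_2,M_3)=\Biext^1(M_1,M_2;M_3)\otimes\QQ$. We do not prove the vanishing conjectures: they amount to the full faithfulness of $\Phi$ (Remark~\ref{vanishing}). The applications below do not need them.

Levine~\cite{Le} constructed the category of mixed Tate motives under the Beilinson--Soul\'e conjecture, hence over number fields. Bloch and Kriz~\cite{BlK} defined a candidate over any field, and Patashnick~\cite{P} and Cao~\cite{C} treated elliptic motives; the comparison of these abelian categories with motivic cohomology is conditional. Iwanari~\cite{Iw} described the triangulated category of motives of abelian type by an equivariant differential graded algebra, and we use his main tool. Nori's category is unconditional, but it receives a functor from $\DMgm(k)$, and its morphisms and extensions are not known to give cycles. Our functor goes in the opposite direction.

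This direction allows us to compute morphisms whose target is also a tensor product of 1-motives. We work in one of two settings:
\begin{itemize}
\item[(H)] $k$ is an algebraically closed subfield of $\CC$, $K=\QQ$, and $\cR$ is the category of mixed Hodge structures;
\item[(T)] $k$ is the perfect closure of a finitely generated field, $K=\QQ_\ell$ with $\ell$ invertible in $k$, and $\cR$ is the category of $\ell$-adic representations of $\mathrm{Gal}(\bar k/k)$.
\end{itemize}
Let $\T(M)\in\cR$ be the realization of a 1-motive $M$. Call a morphism between realizations \textbf{motivic} if it is a $K$-linear combination of realizations of morphisms of $\DMgm(k)$. Between pure motives of the same weight, this means that it is algebraic, that is, a combination of classes of algebraic correspondences.

\begin{thm}\label{hodge}
In the settings {\rm(H)} and {\rm(T)}, let $M_1,\dots,M_l,N_1,\dots,N_m$ be 1-motives over $k$. A morphism
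\[ f:\T(M_1)\otimes\dots\otimes\T(M_l)\longrightarrow\T(N_1)\otimes\dots\otimes\T(N_m) \]
of $\cR$ is motivic if and only if $\Gr^{\W}f$ is algebraic. In particular every $f$ is motivic if the product of the abelian parts of the $M_i$ and $N_j$ satisfies the Hodge conjecture (resp.\ the Tate conjecture over all finite extensions of $k$).
\end{thm}

Thus the Hodge and Tate conjectures for tensor products of 1-motives are equivalent to those for abelian varieties. In the setting (H) the last hypothesis is classical when the abelian parts are products of elliptic curves. The preprint~\cite{OA}, which our proofs do not use, establishes it when they have complex multiplication.

The closest earlier result is Andr\'e's theorem~\cite{A} that the Hodge realization is full on the Tannakian category generated by 1-motives in Nori's category. It produces no morphisms in $\DMgm(k)$. There, morphisms into a single 1-motive are described in~\cite{BM} and~\cite{BK}. Our comparison of unipotent radicals is a Kummer-theoretic argument of the kind used in~\cite{A}, \cite{Be} and~\cite{Jo}.

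As a consequence we obtain Beilinson's Hodge and Tate conjectures in every bidegree for products of smooth curves and semi-abelian varieties, granted the usual conjectures for the abelian part (Corollary~\ref{open}). For such varieties Arapura and Kumar~\cite{AK1,AK2} proved the case of $H^j(\QQ(j))$, where the classes are products of classes of units, and obtained results in lower weights. In general the Hodge tensors of a 1-motive have no finite set of generators (Remark~\ref{nagata}).

The last section concerns the weak form of Wildeshaus' elliptic Zagier conjecture~\cite{W1}. It was known in low weights~\cite{W1,GL}, and in general under the elliptic Beilinson--Soul\'e conjecture~\cite{W2}. Theorem~\ref{zagier} constructs the predicted classes unconditionally, over a fixed field and with no claim of functoriality.

\section*{Notation}

Let $\DM(k)$ be the presentable stable symmetric monoidal $\infty$-category of motives over $k$ with rational coefficients. The homotopy category of its compact objects is $\DMgm(k)$, and it contains the effective geometric motives as a full subcategory. Chow motives form a full subcategory, with $\Hom(N,N'[i])=0$ for $i>0$ (see~\cite{V}). A 1-motive $[X\to G]$ is placed in degrees $0$ and $1$, so that $\QQ(1)=\GG_m[-1]$. For a semi-abelian variety $G$ one has $M(G)=\bigoplus_n\Sym^nG$. This sum is finite, and multiplication by $m$ acts as $m^n$ on $M_n(G)=\Sym^nG$ (see~\cite{AEH}).

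A \textbf{pure motive of abelian type} of weight $w$ is a direct summand of a finite sum of objects $X\otimes(A[-1])^{\otimes n}(r)$, where $X$ is an Artin motive, $A$ is an abelian variety and $w=-n-2r$. It has the form $N[w]$ with $N$ a Chow motive. Hence, if $V$ and $V'$ are pure of weights $w$ and $w'$,
\begin{equation}\label{weights}
\Hom_{\DMgm(k)}(V,V'[i])=0\qquad\text{for } w'-w+i>0.
\end{equation}
Let $\cP$ be the direct sum over $w$ of these categories, with no morphisms between different weights. It is a rigid pseudo-abelian tensor category with $\End(\one)=\QQ$, and each object has a vanishing exterior power. Its quotient $\Num(k)$ by numerical equivalence is the semisimple Tannakian \textbf{category of numerical motives of abelian type}. By Andr\'e--Kahn and O'Sullivan (\cite{AnK} Th\'eor\`emes 9.2.2 and 16.1.1), the projection $\cP\to\Num(k)$ reflects isomorphisms and has a tensor section
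\[ s:\Num(k)\longrightarrow\cP, \]
unique up to tensor isomorphism. Every object of $\cP$ is isomorphic to some $sV$.

The Hodge and $\ell$-adic \textbf{realizations} (\cite{H}, \cite{Iv}) are taken covariant. They are homological functors on $\DMgm(k)$ satisfying the K\"unneth formula. On 1-motives they are concentrated in degree $0$ and agree with the realizations of~\cite{D1} (see~\cite{Vo}, \cite{BK}).

We write $\langle X\rangle$ for the Tannakian subcategory generated by an object $X$. Let $\cT=\langle X\rangle$ be Tannakian over $\QQ$, let $\omega$ be a fibre functor over a field $K$, and let $P$ be its automorphism group. By~\cite{D2}, $\cT$ is the category of coherent sheaves on a gerbe whose base change to $K$ is $BP$. Flat base change gives
\begin{equation}\label{basechange}
\Ext^i_{\cT}(\one,Y)\otimes K=H^i(P,\omega Y)\qquad(i=0,1).
\end{equation}
Since $BP$ is affine over the gerbe, $P$ is reductive if $\cT$ is semisimple. Reductive groups are not assumed connected.

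For a semisimple Tannakian category $\cT$, we denote by $D(\cT)$ the derived $\infty$-category of its ind-objects. All gradings are cohomological, and all algebras are commutative.

\section{Numerical motives in Voevodsky's category}

The section $s$ takes values in a homotopy category. To form algebras and modules we first lift it to $\DM(k)$.

\begin{prop}\label{lift}
There is a colimit-preserving symmetric monoidal functor
\[ F:D(\Num(k))\longrightarrow\DM(k) \]
which induces $s$ on $\Num(k)$, up to tensor isomorphism. Any two such functors are equivalent.
\end{prop}

\begin{proof}
\emph{Step 1.} We use Iwanari's theorem (\cite{Iw} \S3): if $\cC$ is a $\QQ$-linear presentably symmetric monoidal stable $\infty$-category, evaluation at the standard representation identifies the space of colimit-preserving symmetric monoidal functors $D(\Rep\GL_d)\to\cC$ with the space of objects $C$ such that $\Lambda^{d+1}C=0$ and $\Lambda^dC$ is invertible.

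Let $(V_i)_{i\in I}$ represent the simple objects of $\Num(k)$, let $d_i$ be their ranks, and put $G=\prod_i\GL_{d_i}$. The category $D(\Rep G)$ is the coproduct of the $D(\Rep\GL_{d_i})$ among such categories $\cC$. Hence the objects $V_i$ and $sV_i$ define functors
\[ q:D(\Rep G)\longrightarrow D(\Num(k)),\qquad F_0:D(\Rep G)\longrightarrow\DM(k). \]
Every representation of $G$ is a summand of a sum of tensor products of standard representations and their duals. By the first fundamental theorem of invariant theory, the morphisms between such products are generated by permutations, evaluations and coevaluations. Therefore $q$ maps $\Rep G$ to $\Num(k)$, and $s\circ q\cong F_0$ as tensor functors from $\Rep G$ to $\DMgm(k)$. Every object of $\Num(k)$ is isomorphic to some $qX$.

\emph{Step 2.} Apply the right adjoints of $q$ and $F_0$ to the unit objects. We get algebras $B$ and $R$ in $D(\Rep G)$. The algebra $B$ is concentrated in degree $0$, and for $X\in\Rep G$
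\[ \Hom_G(X,B)=\Hom_{\Num(k)}(qX,\one),\qquad \Hom_G(X,H^0R)=\Hom_{\DMgm(k)}(F_0X,\one). \]
The products correspond to tensor products of morphisms. So $s$ defines a morphism of algebras $\sigma:B\to H^0R$.

The functor $Y\mapsto qY\otimes_{qB}\one$ from $B$-modules to $D(\Num(k))$ is fully faithful on the compact generators $B\otimes X$ and their shifts, and it sends them to compact generators. It is therefore a symmetric monoidal equivalence. It is $t$-exact, since its inverse is given by the right adjoint of $q$. In particular
\begin{equation}\label{noext}
\Ext^j_B(Y,Y')=0\quad\text{for $j>0$ and $B$-modules $Y,Y'$ in degree $0$},
\end{equation}
the Ext groups being $G$-equivariant. By the universal property of module categories (\cite{Lu} \S4.8.5), a functor $F$ with $F\circ q\simeq F_0$ is the same as a morphism of algebras $B\to R$. It agrees with $s$ on the morphisms $qX\to\one$, and so by duality on all morphisms, exactly when this morphism induces $\sigma$ on $H^0$. By Step 1, every lift $F$ of $s$ satisfies $F\circ q\simeq F_0$. It remains to show that $\sigma$ lifts to $R$, uniquely up to homotopy.

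\emph{Step 3.} The cotangent complex $L_B$ is concentrated in degree $0$. Indeed, the forgetful functor $D(\Rep G)\to D(\QQ)$ is conservative, $t$-exact, symmetric monoidal and colimit-preserving, so we may forget the action of $G$. Choose a fibre functor on $\Num(k)$ over a field $K$, and bases of the fibres of the $V_i$. For finite $J\subset I$, the group $P_J$ of $\langle\bigoplus_{i\in J}V_i\rangle$ is a reductive subgroup of $G_J=\prod_{i\in J}\GL_{d_i,K}$. By~\eqref{basechange}, $B\otimes K$ is the filtered union of the coordinate rings of the smooth affine varieties $G_J/P_J$. As we are in characteristic $0$, the claim follows.

\emph{Step 4.} Put $R_n=\tau^{\ge-n}\tau^{\le0}R$. Then $R_0=H^0R$, and $\tau^{\le0}R=\lim R_n$ because $D(\Rep G)$ is a product of copies of $D(\QQ)$. For $n\ge1$, the map $R_n\to R_{n-1}$ is a square-zero extension by $(H^{-n}R)[n]$ (\cite{Lu} Corollary 7.4.1.28). The obstruction to lifting a morphism $B\to R_{n-1}$ lies in $\Ext^{n+1}_B(L_B,H^{-n}R)$, and the homotopy classes of lifts form a torsor under $\Ext^n_B(L_B,H^{-n}R)$. Both groups vanish by~\eqref{noext} and Step 3. So $\sigma$ lifts along the whole tower, and a homotopy between two lifts can be built stage by stage. Finally, morphisms $B\to R$ are the same as morphisms $B\to\tau^{\le0}R$.
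\end{proof}

\section{Mixed motives of abelian type}

Let $\cA$ be the image of $\one$ under the right adjoint of $F$. It is an algebra in $D(\Num(k))$. By duality and semisimplicity, for $V,V'\in\Num(k)$ we have
\begin{equation}\label{homA}
\Hom_{\DMgm(k)}(sV,sV'[i])=\Hom(V,H^i(\cA)\otimes V').
\end{equation}
Complexes of ind-objects of $\Num(k)$ form a $\QQ$-linear combinatorial monoidal model category in which all monomorphisms are cofibrations. By~\cite{Lu} Theorem 4.5.4.7, we may therefore represent $\cA$ by a strictly commutative differential graded algebra of ind-objects.

We now discard the cohomology which the vanishing conjectures predict to be zero, by a device familiar from rational homotopy theory. Choose a complement $C$ of $d\cA^0$ in $\cA^1$, and put
\[ \cA'=\one\oplus C\oplus\cA^2\oplus\cA^3\oplus\cdots\ \subset\ \cA. \]
This is a differential graded subalgebra. Since $dC=d\cA^1$,
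\begin{equation}\label{truncation}
H^i(\cA')=0\ \ (i<0),\qquad H^0(\cA')=\one,\qquad H^i(\cA')=H^i(\cA)\ \ (i\ge1).
\end{equation}

Let $\cD(k)$ be the triangulated subcategory of the homotopy category of $\cA'$-modules in $D(\Num(k))$ generated by the modules $\cA'\otimes V$, for $V\in\Num(k)$. We write $V$ for $\cA'\otimes V$. The morphism $\cA'\to\cA$ is adjoint to a morphism of algebras $F\cA'\to\one$, and we put
\[ \Phi(Y)=F(Y)\otimes_{F\cA'}\one. \]
The category $\cD(k)$ is rigid, $\Phi$ is a tensor triangulated functor, and $\Phi V=sV$. We have
\begin{equation}\label{homD}
\Hom_{\cD(k)}(V,V'[i])=\Hom(V,H^i(\cA')\otimes V'),
\end{equation}
and the map from~\eqref{homD} to~\eqref{homA} given by $\Phi$ is induced by $\cA'\to\cA$. The \textbf{category $\MM(k)$ of mixed motives of abelian type} is the full subcategory of $\cD(k)$ consisting of the successive extensions of objects of $\Num(k)$.

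\begin{lem}\label{compare}
For $X,Y\in\MM(k)$, the map
\[ \Hom_{\cD(k)}(X,Y[i])\longrightarrow\Hom_{\DMgm(k)}(\Phi X,\Phi Y[i]) \]
is surjective for $i=1$ and bijective for $i\ge2$.
\end{lem}

\begin{proof}
The assertion says that the fibre of the map of mapping complexes has no cohomology in degrees $\ge2$. This holds for $X,Y\in\Num(k)$ by~\eqref{truncation}, and it is stable under extensions in each variable.
\end{proof}

A \textbf{split 1-motive} is the direct sum of a lattice, an abelian variety and a torus. We regard it also as an object of $\cP$ and of $\Num(k)$.

\begin{lem}\label{cube}
Let $V$ be a tensor product of split 1-motives and let $V'$ be a split 1-motive. Then $\Phi$ is bijective on $\Hom(V,V'[i])$ for every $i\in\ZZ$.
\end{lem}

\begin{proof}
Only $i\le0$ has to be considered. We pass to summands and move Artin factors from $V'$ to $V$ by duality. Thus we may assume that $V=M_n(A_{k'})[-n]$, for an abelian variety $A$ and a finite extension $k'/k$, and that $V'$ is $\one$, $A'[-1]$ with $A'$ an abelian variety, or $\GG_m[-1]$. In these three cases, $\Hom_{\DMgm(k)}(V,V'[i])$ is the part on which multiplication by $m$ acts as $m^n$ in the Zariski cohomology group
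\[ H^{n+i}(A_{k'},\QQ),\qquad H^{n+i-1}(A_{k'},A')_\QQ,\qquad H^{n+i-1}(A_{k'},\GG_m)_\QQ. \]
The first two sheaves are flasque, and the third has cohomology only in degrees $0$ and $1$. A morphism $A_{k'}\to A'$ is a homomorphism plus a constant. By the theorem of the cube, $\mathrm{Pic}(A_{k'})_\QQ$ is the sum of $\mathrm{Pic}^0$, with $n=1$, and of the N\'eron--Severi group, with $n=2$.

So for $i\le0$ these groups vanish unless $i=0$ and $n=0,1,2$ respectively. In that case $V$ and $V'$ have the same weight, and the groups are $\QQ$, $\Hom(A_{k'},A'_{k'})_\QQ$ and $\mathrm{NS}(A_{k'})_\QQ$. They contain no nonzero numerically trivial element, so they equal $\Hom_{\Num(k)}(V,V')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By~\eqref{truncation} and~\eqref{homD}, $\Num(k)$ is a full semisimple abelian subcategory of $\cD(k)$ with no morphisms of negative degree, and it generates $\cD(k)$. By~\cite{BBD} 1.3.13 and 1.3.14, its closure under extensions $\MM(k)$ is the heart of a bounded $t$-structure. Every nonzero object of $\MM(k)$ contains a simple object of $\Num(k)$. Hence $\MM(k)$ has finite length and has the same simple objects as $\Num(k)$.

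(1) The heart is stable under tensor products and duals, since $\Num(k)$ is. It satisfies $\End(\one)=\QQ$. The dimension of an object is the sum of the dimensions of its constituents, hence a non-negative integer. So $\MM(k)$ is Tannakian by~\cite{D2} Th\'eor\`eme 7.1.

By~\eqref{weights} and~\eqref{truncation}, $\Ext^1(V,V')=0$ for pure objects of weights $w\le w'$. By induction on the length, each $Y\in\MM(k)$ has a unique finite increasing filtration $\W_*$ such that $\Gr_wY$ lies in $\Num(k)$ and has weight $w$. Here $\W_wY$ is the largest subobject whose constituents have weights $\le w$. It follows that $\Gr$ is an exact tensor functor.

The $\ell$-adic realization of $\Phi V$, for $V$ simple, is nonzero and concentrated in degree $0$. Hence the $\ell$-adic realization of $\Phi$ restricts to an exact faithful functor on $\MM(k)$, and in degree $i$ it sends $Y\in\cD(k)$ to the realization of $H^i(Y)$. So $\Phi$ is conservative, and faithful on $\MM(k)$.

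(2) This follows from~\eqref{homA}, \eqref{truncation} and~\eqref{homD}. The assertions on $\Ext^1$ and $\Ext^2$ hold for the heart of any $t$-structure.

(3) The essential image contains all pure motives of abelian type. It is stable under extensions by Lemma~\ref{compare} with $i=1$.

(4) The successive extensions of split 1-motives form a Serre subcategory of $\MM(k)$. By Lemma~\ref{cube} and the five lemma, $\Phi$ is bijective on $\Hom(M_1\otimes\dots\otimes M_l,M[i])$ for all $i$ and all objects $M_j,M$ of this subcategory. Taking $l=1$, we see that $\Phi$ identifies it with the closure under extensions of the split 1-motives in $\DMgm(k)$. By~\cite{O} this closure is $\Iso(k)$.

It remains to prove independence of the choices. The section $s$ is unique up to isomorphism, and $F$ is unique by Proposition~\ref{lift}. Let $\cA''\to\cA$ be another morphism of algebras satisfying~\eqref{truncation}. Its fibre $Q$ has no cohomology in degrees $\ge2$. Sullivan's construction gives a quasi-isomorphism $S\to\cA'$, where $S$ is obtained from $\one$ by successively adjoining generators of degrees $\ge1$: start with the free algebra on $H^{\ge1}(\cA')$, and kill repeatedly the kernel on cohomology, which lies in degrees $\ge2$. The obstruction to extending a lift of $S\to\cA$ to $\cA''$ over an ind-object $V$ of generators of degree $n$ lies in $\Hom(V,H^{n+1}Q)=0$. So there is a lift $S\to\cA''$, and it is a quasi-isomorphism by~\eqref{truncation}. Thus $\cA'$ and $\cA''$ are equivalent over $\cA$.
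\end{proof}

\begin{rem}\label{vanishing}
The functor $\Phi$ is fully faithful if and only if $\cA'\to\cA$ is a quasi-isomorphism. By~\eqref{homA}, this means that $\Hom_{\DMgm(k)}(sV,sV'[i])$ vanishes for $i<0$ and equals $\Hom_{\Num(k)}(V,V')$ for $i=0$. This is the common generalization, for motives of abelian type, of the conjectures of Beilinson--Soul\'e and Beauville. If it holds, $\MM(k)$ is the heart of the motivic $t$-structure on the triangulated subcategory of $\DMgm(k)$ generated by these motives.
\end{rem}

\section{Morphisms between tensor products of 1-motives}

In this section we are in the setting (H) or (T). Composing $\Phi$ with the realization gives an exact tensor functor $\T:\MM(k)\to\cR$ which extends the realization of 1-motives. Let $\omega$ be the underlying fibre functor over $K$. We use the following classical facts.
\begin{itemize}
\item[(a)] If $V$ is a split 1-motive, then $\T(V)$ is semisimple and $\End(V)\otimes K=\End_{\cR}(\T V)$.
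\item[(b)] If $V=G[-1]$, where $G$ is the product of an abelian variety and a torus, then the map
\[ \Hom_{\DMgm(k)}(\one,V[1])\otimes K=G(k)\otimes K\longrightarrow\Ext^1_{\cR}(\one,\T V) \]
is injective.
\end{itemize}
In the setting (H), both follow from~\cite{D1} 10.1.3. In the setting (T), (a) follows from the theorems of Tate, Zarhin, Mori and Faltings. The map in (b) is then the Kummer map. It is injective because, for a finitely generated field $k_0$, the group $G(k_0)$ is the product of a finite group and a free abelian group, and because purely inseparable extensions do not change $G(k_0)\otimes\QQ$.

Let $M$ be a 1-motive, and let $P\subset\GL(\omega M)$ be the group of $\langle M\rangle\subset\MM(k)$. Let $P_{\cR}\subset P$ be the group of $\langle\T M\rangle\subset\cR$. It is the Mumford--Tate group, resp.\ the Zariski closure of the image of Galois. Let $U$ be the subgroup of $P$ acting trivially on $\omega(\Gr M)$. It is unipotent, and $P/U$ is the reductive group of $\langle\Gr M\rangle$.

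\begin{prop}\label{radical}
The group $U$ is contained in $P_{\cR}$.
\end{prop}

\begin{proof}
Put $U_{\cR}=U\cap P_{\cR}$. The quotient $P_{\cR}/U_{\cR}$ is reductive by (a). Write $\Gr M=X\oplus A[-1]\oplus X'(1)$ with lattices $X,X'$, and put
\[ V=\Gr\,\W_{-1}(M^\vee\otimes M)=(X^\vee\otimes A[-1])\oplus(X'\otimes A^*[-1])\oplus(X^\vee\otimes X'(1)), \]
where $A^*$ is the dual abelian variety. This is a split 1-motive of the kind considered in (b). Since $\mathrm{Lie}\,U\subset\omega\W_{-1}(M^\vee\otimes M)$, the abelianization $U^{\mathrm{ab}}$ is a representation of $P/U$ which embeds in a power of $\omega V$.

By (a) and~\eqref{basechange}, $\omega V$ is semisimple for $P$ and for $P_{\cR}$, with the same endomorphisms. So every $P_{\cR}$-submodule of a power of $\omega V$ is a $P$-submodule. In particular this holds for the image of $U_{\cR}$ in $U^{\mathrm{ab}}$.

Suppose that $U_{\cR}\ne U$. As $U$ is unipotent, this image is proper. Hence there is a nonzero $P$-equivariant map $\varphi:U^{\mathrm{ab}}\to\omega V$ which kills $U_{\cR}$. By the Hochschild--Serre sequence and~\eqref{basechange},
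\[ \Hom_P(U^{\mathrm{ab}},\omega V)=H^1(P,\omega V)=\Ext^1_{\langle M\rangle}(\one,V)\otimes K\subset\Ext^1_{\MM(k)}(\one,V)\otimes K. \]
By Theorem~\ref{mainthm} (2) and (b), the image of $\varphi$ in $\Ext^1_{\cR}(\one,\T V)$ is nonzero. But this image comes from the restriction of $\varphi$ in $H^1(P_{\cR},\omega V)=\Hom_{P_{\cR}}(U_{\cR}^{\mathrm{ab}},\omega V)$, which is zero. This is a contradiction.
\end{proof}

\begin{prop}\label{classes}
Let $Y\in\langle M\rangle$ and $v\in\Hom_{\cR}(\one,\T Y)$. Then $v$ lies in $\T(\W_0Y)$, and $v$ is motivic if and only if its image $\bar v$ in $\T(\Gr_0Y)$ is algebraic.
\end{prop}

\begin{proof}
By Proposition~\ref{radical}, $v\in(\omega Y)^U$. This is a semisimple $P$-module whose constituents occur in $\omega(\Gr Y)$. It is therefore the sum of the images of the $P$-equivariant maps $\omega(\Gr Y)\to\omega Y$. By~\eqref{basechange}, these maps are $K$-linear combinations of morphisms $\Gr Y\to Y$ of $\MM(k)$. Hence $v$ lies in the realization of the largest semisimple subobject of $Y$. Realizations of pure motives of nonzero weight have no invariants, so $v\in\T(Y_0)$, where $Y_0$ is the part of weight $0$ of this subobject.

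The map $Y_0\to\Gr_0Y$ is injective, and it has a retraction because $\Num(k)$ is semisimple. We obtain a morphism $r:\Gr_0Y\to Y_0\subset Y$ with $v=\T(r)\bar v$. If $\bar v$ is algebraic, composition with $\Phi(r)$ shows that $v$ is motivic.

Conversely, $\Hom(\one,\Phi(Y/\W_0Y))=0$ by~\eqref{weights}. So every morphism $\one\to\Phi Y$ lifts to $\Phi(\W_0Y)$, and gives a morphism to the Chow motive $\Phi(\Gr_0Y)$. Hence $\bar v$ is algebraic if $v$ is motivic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hodge}]
Let $M$ be the sum of the $M_i$ and the $N_j$. Apply Proposition~\ref{classes} to $Y=(\bigotimes M_i)^\vee\otimes\bigotimes N_j$ and to the class $v$ defined by $f$. Then $\bar v=\Gr^{\W}f$, which gives the first assertion. Let $A$ be the abelian part of $M$. The Chow motive $\Phi(\Gr_0Y)$ is a summand of a sum of motives $M(A_{k'})(r)[2r]$ with $k'/k$ finite. This gives the second assertion.
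\end{proof}

\begin{cor}\label{section}
In the setting {\rm(H)}, assume that the powers of the abelian part of $M$ satisfy the Hodge conjecture. Then $\T:\langle M\rangle\to\langle\T M\rangle$ is an equivalence. Consequently there is a tensor functor $\langle\T M\rangle\to\DMgm(k)$ which is a section of the Hodge realization, sends $\T M$ to $M$, and sends short exact sequences to distinguished triangles.
\end{cor}

\begin{proof}
Let $V\in\langle\Gr M\rangle$. A Hodge class in $\T V$ is the realization of a morphism $g:\one\to sV$ of $\cP$. If $\bar g$ is its numerical class, $g-s(\bar g)$ is homologically trivial by Lieberman's theorem~\cite{Li}. So the class is fixed by $P$. Thus the reductive subgroup $P_{\cR}/U$ of $P/U$ has the same invariants as $P/U$ in every representation. The two groups are then equal (\cite{D3} Proposition 3.1), and $P_{\cR}=P$. The required functor is $\Phi\circ\T^{-1}$.
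\end{proof}

\begin{cor}\label{open}
Let $Z$ be a product of smooth curves and semi-abelian varieties over $k$. Let $A$ be the product of the Jacobians of the smooth compactifications of the curves and of the abelian parts of the semi-abelian varieties. If $A$ satisfies the Hodge conjecture (resp.\ the Tate conjecture over all finite extensions of $k$), then
\[ H^i_{\cM}(Z,\QQ(j))\otimes K\longrightarrow\Hom_{\cR}(\one,H^i(Z)(j)) \]
is surjective for all $i$ and $j$.
\end{cor}

\begin{proof}
The motive of a curve lies in the derived category of $\Iso(k)$, which has homological dimension $\le1$ (see~\cite{O}). So it is a sum of shifts of 1-motives. For a semi-abelian variety, $M(G)=\bigoplus_n\Lambda^n(G[-1])[n]$. Hence $M(Z)=\bigoplus_i\Phi(Y_i)[i]$, with $Y_i\in\langle M\rangle$ for a 1-motive $M$ which we may assume to contain $\QQ(1)$. The Chow motive $\Phi(\Gr_0(Y_i^\vee(j)))$ is a summand of a sum of motives $M(A_{k'})(r)[2r]$. Now $H^i(Z)(j)=\T(Y_i^\vee(j))$, and $\Hom(\one,\Phi Y_i^\vee(j))$ is a summand of $H^i_{\cM}(Z,\QQ(j))$. We conclude by Proposition~\ref{classes}.
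\end{proof}

For general smooth varieties over $\CC$ this map is not surjective (\cite{Ja} \S9).

\begin{rem}\label{nagata}
Let $\GG_a^9$ act on $(\QQ^2)^9$ by one transvection in each factor. Following Nagata and Mukai, Totaro~\cite{To} gives a subgroup $\GG_a^3\subset\GG_a^9$ over $\QQ$ whose ring of invariants is not finitely generated. Let the integer vectors $(\alpha_i),(\beta_i),(\gamma_i)$ span this subgroup. Put $a_i=2^{\alpha_i}3^{\beta_i}5^{\gamma_i}$, and let $M$ be the sum over $\overline{\QQ}$ of the nine 1-motives $[\ZZ\to\GG_m]$, $1\mapsto a_i$.

Then $P_{\cR}=P=U\rtimes\GG_m$ with $U\subset\GG_a^9$. An integral linear form $(\lambda_i)$ vanishes on $U$ exactly when the extension class $\prod a_i^{\lambda_i}$ is torsion. So $U$ is Totaro's subgroup, and the ring of Hodge tensors
\[ \bigoplus_{n,j}\Hom_{\cR}(\QQ(j),\Sym^n\T M)=\Sym(\omega M)^U \]
is not finitely generated. All its elements are motivic by Theorem~\ref{hodge}.
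\end{rem}

\section{Elliptic polylogarithms}

Beilinson and Deligne~\cite{BD} derive the weak Zagier conjecture from a Tannakian category of mixed motives, and Wildeshaus~\cite{W1} adapts their argument to elliptic curves. We show that $\MM(k)$ is sufficient for this argument.

Let $E$ be an elliptic curve over a field $k$ embeddable in $\CC$, and put $E^\circ=E\setminus\{0\}$. Let $\sH=E[-1]$, so that $\Lambda^2\sH=\QQ(1)$ and $\sH^\vee(1)=\sH$, and let $V_m=(\Sym^m\sH)(1)$. For $x\in E(k)$, let $L_x$ be the 1-motive $[\ZZ\to E]$, $1\mapsto x$, and let $S^n_x=\Sym^nL_x\in\MM(k)$. For $n\geq1$ the inclusion $\sH\subset L_x$ gives the exact Koszul sequence
\begin{equation}\label{koszul}
0\longrightarrow S^{n-1}_x(1)\stackrel{\kappa}{\longrightarrow}\sH\otimes S^n_x\stackrel{\mu}{\longrightarrow}S^{n+1}_x\longrightarrow\one\longrightarrow0.
\end{equation}

We use the following results of Huber and Kings (\cite{HK} \S\S4--5).
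\begin{itemize}
\item The symmetric powers $\Log^{(n)}$ of the Kummer motive of the tautological point form a projective system of motives over $E$, with fibres $x^*\Log^{(n)}=\Phi S^n_x$. In characteristic $0$, the direct image of this pro-object on $\mathrm{Spec}\,k$ is $\QQ(-1)[-2]$.
\item There are compatible classes $\pol^{(n)}\in\Hom_{E^\circ}(\one,\sH\otimes\Log^{(n)}[1])$. For $n\ge1$, the residue of $\pol^{(n)}$ at $0$ is the canonical element of $\sH^\vee\otimes\sH\subset\sH^\vee\otimes\bigoplus_{m\le n}\Sym^m\sH$.
\end{itemize}

Choose an embedding $k\subset\CC$. Here we use the Hodge realization of~\cite{Tu}, which commutes with the six operations. It therefore sends $\pol$ to the elliptic polylogarithm of Beilinson and Levin, which is characterized by its residue. The real mixed Hodge structure of $L_x$ splits uniquely. So the real Hodge class of $x^*\pol^{(n)}$ has a component in $\Ext^1(\RR,\sH\otimes\Sym^{m+1}\sH)$ for $0\le m<n$. It has the form $\kappa(G_m(x))$, with $G_m(x)\in\Ext^1(\RR,V_m)$ independent of $n$ up to a rational normalization. By~\cite{BL} \S3 (see also~\cite{W1}), the coordinates of $G_m(x)$ are, up to nonzero factors independent of $x$, the \textbf{Eisenstein--Kronecker series}
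\[ \sum_{\gamma\in\Gamma\setminus\{0\}}\frac{\chi_x(\gamma)}{\gamma^{a+1}\bar\gamma^{b+1}}\qquad(a+b=m), \]
regularized as usual for $m=0$. Here $E(\CC)=\CC/\Gamma$, and $\chi_x$ is the character of $\Gamma$ defined by $x$.

\begin{lem}\label{pol}
The class $\pol^{(0)}$ is a rational multiple of the tautological point. For $x\in E^\circ(k)$ and $n\geq1$, there is $p_x\in\Ext^1_{\MM(k)}(\one,\sH\otimes S^n_x)$ with $\Phi(p_x)=x^*\pol^{(n)}$ and $\mu(p_x)=0$.
\end{lem}

\begin{proof}
The multiplication $\mu:\sH\otimes\Log^{(n)}\to\Log^{(n+1)}$ is defined over $E$, and it commutes with the transition maps up to nonzero rational factors. It kills the residue of $\pol^{(n)}$, which is an alternating tensor. So $\mu(\pol^{(n)})$ extends to $E$ for every $n$. The pro-group $\Hom_E(\one,\Log^{(n)}[1])$ is isomorphic to $\Hom(\one,\QQ(-1)[-1])=0$. Hence $\mu(\pol^{(n)})=0$ for every $n$. For $n=0$, the triangle $\sH\to\Log^{(1)}\to\one$ now gives the first assertion.

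Let $C\in\cD(k)$ be the cone of the map $\mu$ in~\eqref{koszul}. We have shown that $x^*\pol^{(n)}$ comes from $\Hom(\one,\Phi C)$. There is a distinguished triangle
\[ S^{n-1}_x(1)[1]\longrightarrow C\longrightarrow\one\longrightarrow S^{n-1}_x(1)[2]. \]
Apply $\Hom(\one,-)$. By Lemma~\ref{compare}, $\Phi$ is surjective on the first term and injective on the last. It is bijective on $\End(\one)$. So $\Hom(\one,C)\to\Hom(\one,\Phi C)$ is surjective. We take for $p_x$ the image of a lift under $C\to\sH\otimes S^n_x[1]$.
\end{proof}

\begin{thm}\label{zagier}
Fix $N\ge0$. Put $B_{-1}=E(k)\otimes\QQ$ and $\{x\}_{-1}=x$. There are $\QQ$-vector spaces $B_m$, for $0\le m\le N$, spanned by symbols $\{x\}_m$ with $x\in E^\circ(k)$, such that:
\begin{enumerate}
\item $\{x\}_m\mapsto\{x\}_{m-1}\otimes x$ defines a linear map $d_m:B_m\to B_{m-1}\otimes E(k)$;
\item there is an injective linear map
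\[ \varphi_m:\ker d_m\longrightarrow\Hom_{\DMgm(k)}(\one,V_m[1])\subset H^{m+1}_{\cM}(E^m,\QQ(m+1)); \]
\item for every embedding $k\subset\CC$, the real regulator of $\varphi_m(\sum a_i\{x_i\}_m)$ is $\sum a_iG_m(x_i)$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $n=N+1$, and choose $p_x$ for each $x$. Use the Betti realization of $\Gr$ as fibre functor on $\MM(k)$. Its group is the semi-direct product of the pro-reductive group $P_0$ of $\Num(k)$ and a pro-unipotent group with Lie algebra $\fu$. The groups $\Ext^1_{\MM(k)}(\one,Y)$ are computed by continuous $P_0$-equivariant cochains of $\fu$. If $Y$ has negative weights there are no nonzero coboundaries, so each class has a unique cocycle. The Lie algebra $\fu$ comes from a pro-object of $\Num(k)$ (\cite{D2} \S8), and equivariant cochains are morphisms of pro-objects. So the construction below does not depend on the embedding.

Let $\xi_x:\fu\to\sH$ be the cocycle of $L_x$. It is additive in $x$. Let $t$ be the generator of $\Gr_0L_x$, and identify $\Gr S^n_x$ with $\bigoplus_{m\le n}\Sym^m\sH$ by means of the elements $t^{n-m}/(n-m)!$. Then $u\in\fu$ acts as multiplication by $\xi_x(u)$. So the cocycle of $p_x$ has components $c_m:\fu\to\sH\otimes\Sym^m\sH$ with
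\[ c_m([u,v])=\xi_x(u)\,c_{m-1}(v)-\xi_x(v)\,c_{m-1}(u)\qquad(1\le m\le n). \]
By Lemma~\ref{pol}, $c_0=\lambda\xi_x$ with $\lambda\in\QQ$ independent of $x$. Moreover $\mu\circ c$ is the coboundary of a vector of weight $0$, hence a multiple of $\xi_x$. So $\mu\circ c_m=0$ for $m\ge1$. By~\eqref{koszul}, $c_{m+1}=\kappa\circ b_{x,m}$ for unique cochains $b_{x,m}:\fu\to V_m$, $0\le m\le N$. Since $\kappa$ is injective and $\Sym(\sH)$-linear,
\[ b_{x,m}([u,v])=\xi_x(u)\,b_{x,m-1}(v)-\xi_x(v)\,b_{x,m-1}(u)\qquad(m\ge1), \]
and $b_{x,0}([u,v])$ is a fixed rational multiple of $\xi_x(u)\wedge\xi_x(v)$. Put $b_{x,-1}=\xi_x$. In all cases, the differential of $b_{x,m}$ is a fixed bilinear function of $(b_{x,m-1},\xi_x)$.

We construct $B_m$ by induction, so that $\{x\}_m\mapsto b_{x,m}$ is a well-defined linear map. This holds for $m=-1$. Given $B_{m-1}$, let $Z_m$ be the kernel of
\[ \QQ[E^\circ(k)]\longrightarrow B_{m-1}\otimes E(k),\qquad[x]\longmapsto\{x\}_{m-1}\otimes x. \]
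For $\sum a_i[x_i]\in Z_m$, the cochain $\sum a_ib_{x_i,m}$ is a cocycle. By Theorem~\ref{mainthm} (2) we get a linear map
\[ \varphi_m:Z_m\longrightarrow\Ext^1_{\MM(k)}(\one,V_m)=\Hom_{\DMgm(k)}(\one,V_m[1]), \]
whose kernel consists of the elements with $\sum a_ib_{x_i,m}=0$. Put $B_m=\QQ[E^\circ(k)]/\ker\varphi_m$. This continues the induction, and gives (1) and (2).

The real Hodge realization gives a homomorphism $\rho$ to $\fu_\RR$ from the Lie algebra of the unipotent radical of the group of real mixed Hodge structures. The real regulator is the pull-back of cocycles by $\rho$. Since $L_x$ splits over $\RR$, we have $\xi_x\circ\rho=0$. So each $b_{x,m}\circ\rho$ is a cocycle. As $\Phi(p_x)=x^*\pol^{(n)}$, its class is $G_m(x)$. This proves (3).
\end{proof}

\end{document}
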